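\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Defn}[Thm]{Definition}
\newtheorem{Notation}[Thm]{Notation}
\newtheorem{Remark}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\fr}{\mathrm{free}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\qn}[1]{|\!|\!| #1 |\!|\!|}

\begin{document}

\title[Gaussian equivalence for matrix Wiener chaos]
{Gaussian equivalence and free models for matrix-valued Wiener chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $d\times d$ random matrices whose entries are polynomials of degree at most $q$ in Gaussian variables. No symmetry and no independence of entries is assumed. We only require the flattenings of the coefficient tensor that separate the two matrix indices to be bounded, and those that keep them together to be small compared with $(\log d)^{-q/2}$. We prove that such a matrix is exactly a product of $q$ random matrices of size $O(d)$ with the following property. Replacing the factors by Gaussian matrices, or by operator-valued semicircular elements, with the same mean and covariance changes the spectrum and the eigenvalue distribution arbitrarily little. The same holds jointly for several matrices. Thus every such Wiener chaos behaves like a Wigner chaos of the same degree, and is governed by a matrix Dyson equation of size $O(d)$. The main tool is a regularity lemma for matrix-valued kernels in operator norm. For the Hermite trace polynomials of the Hermitian Brownian motion we identify the model, and obtain strong convergence uniformly in the kernel.
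\end{abstract}

\maketitle

\section{Introduction}

Let $g_1,\dots,g_n$ be independent standard Gaussian variables, and let $X=A_0+\sum_i A_i g_i$ be a self-adjoint $d\times d$ matrix with $\E X^2$ bounded. Substituting free semicircular elements for the $g_i$ produces a deterministic operator $X^{\fr}$. If the covariance matrix of the entries of $X$ has norm smaller than a suitable power of $1/\log d$, then this operator describes $X$ in the following ways \cite{BBvH,BCSvH}.
\begin{itemize}
\item \textbf{Distribution}: the eigenvalue distribution of $X$ is close to the distribution of $X^{\fr}$.
\item \textbf{Spectrum}: the two spectra are close in the Hausdorff distance.
\item \textbf{Strong convergence}: polynomials in several such matrices have almost the same norms as the corresponding polynomials in their free models.
\end{itemize}
The model depends only on the mean and covariance of $X$, and it can be computed from a matrix Dyson equation \cite{HRS}. This phenomenon is called intrinsic freeness. It contains the theorem of Haagerup and Thorbj{\o}rnsen \cite{HT} on GUE matrices.

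Suppose now that the entries of $X$ are polynomials of degree at most $q$ in the $g_i$. We call such an $X$ a matrix chaos. Mean and covariance no longer suffice. For a GUE matrix $G$, the spectrum of $G^2-1$ approaches $[-1,3]$, whereas a centered Gaussian matrix has a symmetric law. The correct model, $s^2-1$, uses the factorization $G^2=G\cdot G$, and a general chaos comes with no factorization.

Free models are known for special families. Anshelevich and Buzinski \cite{AB} developed the chaos decomposition of the $N\times N$ Hermitian Brownian motion in terms of Hermite trace polynomials. They showed that at the parameter value corresponding to $N=\infty$ these become the Chebyshev polynomials in semicircular elements, which span the Wigner chaos of \cite{BS}. For kernel matrices and entrywise functions of matrix products there are ``Gaussian equivalence'' theorems; see for example \cite{ElK,CS,BP,DLMY}. For a general chaos, the closest result we know is due to Bandeira, Lucca, Nizi\'c-Nikolac and van Handel \cite{BLNvH}. They attach two numbers to the coefficient tensor. The first, $\sigma$, is the largest norm of a flattening that separates the row index from the column index. The second, $v$, is the largest norm of a flattening that keeps them together. For a decoupled homogeneous chaos they prove
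\[
c_q\,\sigma\le \E\norm{X}\le C_q\bigl(\sigma+(\log(d+n))^{(q+2)/2}\,v\bigr).
\]
This determines the norm up to a constant factor. It does not provide a model for the spectrum.

We show that a free model exists whenever $v$ is small. Given $q$ and $\varepsilon$, there are $\delta$ and $C$ such that every self-adjoint chaos with $\sigma\le1$ and $v\le\delta(\log 2d)^{-q/2}$ has an exact factorization
\[
X=Y_1Y_2\cdots Y_q
\]
into rectangular chaoses of size at most $Cd$, for which
\[
d_H\bigl(\mathrm{sp}(X),\ \mathrm{sp}(Y_1^{\fr}Y_2^{\fr}\cdots Y_q^{\fr})\bigr)\le\varepsilon
\]
with probability at least $1-\varepsilon$. Here $(Y_j^{\fr})$ is the operator-valued semicircular family with the same mean and covariance as $(Y_j)$, and the factors may involve auxiliary Gaussian variables. The eigenvalue distribution and the norms of polynomials in several chaoses are captured as well, and Gaussian matrices may be used in place of semicircular ones. The full statement is Theorem~\ref{Thm:Main}. So all three properties above hold in every degree, and Gaussian equivalence holds without any structural assumption. The factorization is not unique, and our proof does not give explicit values of $\delta$ and $C$.

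For scalar polynomials, Kane \cite{Kane} and De and Servedio \cite{DS} have structure theorems of a related kind. In particular, a Gaussian polynomial is approximately a function of boundedly many nearly Gaussian ones. That decomposition is controlled by $L^2$ estimates, which do not see individual eigenvalues. We need a decomposition in operator norm, and it has to work on the row side and the column side at once. This is Lemma~\ref{Lemma:Regularity}. We combine it with a slow interpolation modeled on quasicentral approximate units \cite{Arveson}.

Several other ingredients are borrowed. Estimates through flattenings go back to \cite{HP,Buchholz}. Creation and annihilation operators on polynomials are used in \cite{BKNPW} to prove concentration for Gaussian matrix series. The relations we find among such operators are those of Pimsner's Toeplitz algebras \cite{Pimsner}. We pass from crude to sharp norm bounds by the usual device of applying a Haagerup-type inequality \cite{Haagerup,Bozejko} to high powers. None of the matrix concentration results mentioned above is used in the proofs.

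Section~\ref{Sec:Prelim} fixes the notation. In Section~\ref{Sec:Quantized} we estimate normal-ordered operators by flattenings. In Section~\ref{Sec:Algebra} we show that these operators asymptotically form a Toeplitz algebra, which computes the norms of the random matrices, and we prove a comparison principle in it. Section~\ref{Sec:Regularity} contains the regularity lemma, and Section~\ref{Sec:Model} the main theorem. In Section~\ref{Sec:Hermite} we return to Hermite trace polynomials.

\section{Preliminaries}\label{Sec:Prelim}

\subsection{Kernels and flattenings}
Write $[k]=\{1,\dots,k\}$. A \emph{kernel} of order $k\ge 0$ is a family $A=(A_\bi)_{\bi\in[n]^k}$ of complex matrices of a common, possibly rectangular, size. We view it as a tensor with legs $0,1,\dots,k+1$. Leg $0$ is the row index, leg $k+1$ is the column index, and the others are the \emph{Gaussian legs}. For a set $S$ of legs, the flattening $A[S]$ is the matrix whose rows are indexed by the legs in $S$ (the outputs) and whose columns are indexed by the remaining legs (the inputs). Thus $A[S^c]=A[S]^T$.

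The set $S$ is \emph{separating} if it contains exactly one of $0$ and $k+1$. It is \emph{inner} if $S$ or $S^c$ is a non-empty subset of $[k]$. As in \cite{BLNvH}, put
\[
\sigma(A)=\max_{S\text{ separating}}\norm{A[S]},\qquad v(A)=\max_{S\text{ inner}}\norm{A[S]},
\]
with $v(A)=0$ if $k=0$. The adjoint kernel is $A^*=(A_\bi^*)$. If $A$ is symmetric in its Gaussian legs, we write $\norm{A}_r=\norm{A[\{0,\dots,r\}]}$. Then $\sigma(A)=\max_r\norm{A}_r$ and $\norm{A^*}_r=\norm{A}_{k-r}$.

The product $A\cdot B$ of two kernels is the kernel $(A_\bi B_{\mathbf j})$. A \emph{contraction} of $A$ and $B$ is obtained from $A\cdot B$ by pairing some Gaussian legs of $A$ (possibly none) with Gaussian legs of $B$, and summing over each pair. Its \emph{link} consists of the paired legs, together with the column of $A$ and the row of $B$.

\subsection{Wiener chaos}
See \cite{Janson} for background. Let $\Gamma$ be the space of polynomials in $g_1,\dots,g_n$ with the $L^2$ inner product, and $\Gamma_j$ the subspace of degree at most $j$. The operators $a_i=\partial_i$ and $a_i^*=g_i-\partial_i$ satisfy $a_ia_j^*=\delta_{ij}+a_j^*a_i$, and $\sum_i a_i^*a_i\le j$ on $\Gamma_j$. For a kernel $A$ and $I\subset[k]$, define
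\[
\Op_I(A)=\sum_\bi A_\bi\otimes\prod_{t\in I}a_{i_t}^*\prod_{t\notin I}a_{i_t},
\qquad V(A)=\Op_{[k]}(A),\qquad W(A)=\sum_{I\subset[k]}\Op_I(A).
\]
We speak of creation legs ($t\in I$) and annihilation legs ($t\notin I$). The operator $W(A)$ is multiplication by the random matrix $\sum_\bi A_\bi :\!g_{i_1}\cdots g_{i_k}\!:$. By Wick's theorem, $\Op_I(A)\Op_J(B)$ is the sum of the normal-ordered operators of all the contractions that pair annihilation legs of $A$ with creation legs of $B$. For any such operator $T$, we denote by $\E T$ its compression to the constant polynomials.

A \emph{chaos} of degree at most $q$ is a random matrix $X=\sum_{k\le q}W(A^{(k)})$ with symmetric kernels $A^{(k)}$. Every matrix of polynomials has a unique such form. We set $\sigma(X)=\max_k\sigma(A^{(k)})$ and $v(X)=\max_kv(A^{(k)})$.

\subsection{Gaussian and free equivalents}
Given a finite family of chaoses, expand each member as $Y=\E Y+\sum_\beta Y_\beta\phi_\beta$ in one orthonormal system of real centered polynomials. Define
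\[
Y^{G}=\E Y+\sum_\beta Y_\beta h_\beta,\qquad Y^{\fr}=\E Y\otimes1+\sum_\beta Y_\beta\otimes s_\beta .
\]
Here the $h_\beta$ are new independent standard Gaussians, and $s_\beta=\ell_\beta+\ell_\beta^*$ are the semicircular elements on the full Fock space, with vacuum state $\tau$. Up to isomorphism, these families depend only on the means and the joint covariance of the real and imaginary parts of the entries. For symmetric $A$ of order $k\geq 1$, the kernel of $W(A)^G$ is $\sqrt{k!}\,A$ with its Gaussian legs merged into one. Hence
\begin{equation}\label{Eq:Gauss}
\sigma(Y^G)\le C_q\,\sigma(Y),\qquad v(Y^G)\le C_q\,v(Y)
\end{equation}
for $Y$ of degree at most $q$.

On the full Fock space, say that an operator has \emph{type} $(r,s)$ if it is a sum of terms $K\otimes\ell_{i_1}\cdots\ell_{i_r}\ell^*_{j_1}\cdots\ell^*_{j_s}$ with matrix coefficients $K$. Such an operator attains its norm on level $s$. Let $T=\sum T_{r,s}$ be a finite sum of operators of the indicated types. The block of $T_{r,s}$ from level $s$ to level $r$ is the same block of $T$, minus an amplification of the block of $T$ from level $s-1$ to level $r-1$. Therefore
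\begin{equation}\label{Eq:Free-Haagerup}
\norm{T_{r,s}}\le 2\,\norm{T|_{\text{levels}\le s}} .
\end{equation}

\section{Quantized flattenings}\label{Sec:Quantized}

Fix an integer $p\ge1$. Let $\alpha_i$ be the restriction of $a_i$ to $\Gamma_p$. It is a real matrix in the Hermite basis, and $\alpha_i^*$ is the compression of $a_i^*$.

\begin{Defn}
Let $S$ be a set of legs of $A$, and $Q\subset[k]$. In $A[S]$, each Gaussian leg $t$ contributes a tensor factor $e_{i_t}$ if $t\in S$, and $e_{i_t}^T$ if $t\notin S$. Let $A[S,Q]$ be obtained by replacing this factor, for each $t\in Q$, with $\alpha_{i_t}^*$ or $\alpha_{i_t}$ respectively, acting on a separate copy of $\Gamma_p$. Put
\[
\qn{A}_S=\max_Q\norm{A[S,Q]},\qquad
u(A)=\max_{S\text{ inner}}\max\bigl(\qn{A}_S,\ \sqrt p\,\norm{A[S]}\bigr).
\]
\end{Defn}

Transposition gives $\qn{A}_S=\qn{A}_{S^c}$. The column $(\alpha_i)_i$ has norm at most $\sqrt p$, so $\norm{A[S,Q]}\le p^{|Q|/2}\norm{A[S]}$, and
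\begin{equation}\label{Eq:u-v}
u(A)\le p^{k/2}\,v(A).
\end{equation}
Adjoining variables on which $A$ does not depend leaves these quantities unchanged, as one sees by decomposing according to the degree in the new variables.

\begin{Lemma}\label{Lemma:Contraction}
Let $M$ be a contraction of $A$ and $B$ with link $\lambda$. Let $S=S_A\cup S_B$ be a set of legs of $M$, split according to their origin. Then
\[
\qn{M}_S\le\qn{A}_{S_A}\qn{B}_{S_B\cup\lambda},\qquad
\qn{M}_S\le\qn{A}_{S_A\cup\lambda}\qn{B}_{S_B},
\]
and the same inequalities hold for ordinary flattenings. In particular, suppose that $S$ contains the row of $M$ but not its column, omits a Gaussian leg coming from $A$, and contains a Gaussian leg coming from $B$. Then
\begin{equation}\label{Eq:Crossing}
\qn{M}_S\le u(A)\,u(B).
\end{equation}
\end{Lemma}

\begin{proof}
Leave the link unquantized. Up to the order of the tensor factors, $M[S,Q]$ is the composition of amplifications of $A[S_A,Q_A]$ and $B[S_B\cup\lambda,Q_B]$. Since distinct legs use distinct copies of $\Gamma_p$, it is also the composition, in the other order, of amplifications of $A[S_A\cup\lambda,Q_A]$ and $B[S_B,Q_B]$. In the situation of \eqref{Eq:Crossing}, both $S_A\cup\lambda$ and $S_B$ are inner.
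\end{proof}

\begin{Lemma}\label{Lemma:Decoupling}
Divide $Q$ into groups. Modify $A[S,Q]$ by letting the legs of each group act, by $a^*$ and $a$ in normal order, on one common copy of $\Gamma$. The compression of the resulting operator to the corresponding copies of $\Gamma_p$ has norm at most $k^{k/2}\norm{A[S,Q]}$.
\end{Lemma}

\begin{proof}
For a group of $l$ legs, let $Jf=f\bigl((g^{(1)}+\dots+g^{(l)})/\sqrt l\bigr)$. This is an isometry from $\Gamma_p$ into $\Gamma_p^{\otimes l}$, and $\alpha_i^{(t)}J=l^{-1/2}J\alpha_i$ for each $t$. So compressing $A[S,Q]$ by these isometries gives the modified operator, multiplied by $l^{-l/2}$ for each group.
\end{proof}

\begin{Prop}\label{Prop:Strong}
For separating $S$, we have $\qn{A}_S\le\norm{A[S]}+C_k\,u(A)$.
\end{Prop}

\begin{proof}
We may assume that $0\in S$. Let $\hat A$ be $A[S,Q]$ with each $\alpha_i^*$ replaced by $a_i^*$. Then $\norm{A[S,Q]\xi}\le\norm{\hat A\xi}$. In $\hat A^*\hat A$, apply $a_ia_j^*=\delta_{ij}+a_j^*a_i$ on each leg of $Q\cap S$. We obtain one term for each $T\subset Q\cap S$, namely the set of legs where the second summand is chosen.

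The term with $T=\emptyset$ is $A[S,Q\setminus S]^*A[S,Q\setminus S]$. For $T\neq\emptyset$, the term is a normal-ordered operator as in Lemma~\ref{Lemma:Decoupling}, for the contraction of $A^*$ and $A$ along $S\setminus T$. In it, the legs $T$ of $A^*$ are inputs and the legs $T$ of $A$ are outputs. By \eqref{Eq:Crossing}, its compression has norm at most $C_ku(A)^2$. Therefore
\[
\norm{A[S,Q]}\le\norm{A[S,Q\setminus S]}+C_ku(A).
\]
The same argument applied to the transpose removes the remaining quantized legs.
\end{proof}

\section{The algebra of tame operators}\label{Sec:Algebra}

\begin{Notation}
In Sections~\ref{Sec:Algebra} and \ref{Sec:Regularity} and in Proposition~\ref{Prop:Induction}, all objects are sequences indexed by a suppressed parameter $N$. Limits, and the symbols $o(1)$ and $O(d)$, refer to a fixed free ultrafilter. Inequalities between sequences are meant in the limit. We fix sequences $d$ and $p$ with
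\[
p/\log 2d\to\infty .
\]
Orders of kernels and numbers of terms in sums do not depend on $N$. The number of Gaussian variables is arbitrary, and we freely adjoin new ones.
\end{Notation}

\begin{Defn}
A kernel is \emph{tame} if both its matrix dimensions are $O(d)$, $\sigma(A)$ is bounded, and $u(A)\to0$. A chaos is tame if its kernels are.
\end{Defn}

A tame kernel of order $0$ is a bounded deterministic matrix. By \eqref{Eq:Gauss} and \eqref{Eq:u-v}, if $Y$ is a tame chaos then so is $Y^G$.

\begin{Lemma}\label{Lemma:Tame}
\begin{enumerate}
\item[(a)] Tameness is preserved by linear combinations, adjoints, permutations of Gaussian legs, restriction of a leg to a subset of the variables, and contractions. In particular, products of tame chaoses are tame.
\item[(b)] Let $K$ be tame of order $k$, $S=\{0,\dots,s\}$ with $0\le s\le k$, and $\eta>0$. Let $\Pi$ be the spectral projection of $K[S]K[S]^*$ for $[\eta^2,\infty)$, acting on the legs in $S$. Then $\Pi K=M\cdot M'$ for tame kernels $M,M'$ of orders $s$ and $k-s$.
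\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Restricting a quantized leg amounts to taking half the difference between the operator and its conjugate by a change of signs of variables. So only contractions need comment. By Lemma~\ref{Lemma:Contraction}, a separating flattening of a contraction is bounded by a product of two separating ones. Now let $S$ be a non-empty set of Gaussian legs. Use the first inequality of that lemma if $S_A\ne\emptyset$, and the second otherwise. In both cases one factor is inner and the other is separating. The quantized separating norms are bounded by Proposition~\ref{Prop:Strong}.

(b) Let $F$ be the corresponding spectral subspace of $K[S]^*K[S]$. Its dimension is at most $\eta^{-2}\norm{K}_{HS}^2=O(d)$. Let $M$ be the restriction of $K[S]$ to $F$, viewed as a kernel with column space $F$. Let $M'=(K[S]|_F)^{-1}\Pi K[S]$, viewed as a kernel with row space $F$. Then $M$ is obtained from $K$ by applying an operator of norm at most $1$ to the legs outside $S$, taken together. Likewise $M'$ is obtained by applying an operator of norm at most $1/\eta$ to the legs in $S$. So each flattening of $M$ or $M'$, quantized or not, is bounded by a constant times a flattening of $K$ of the same kind.
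\end{proof}

Let $\mc T$ consist of the finite sums of operators $\Op_I(K)$ with $K$ tame. By Wick's theorem it is closed under adjoints, and under products whenever the matrix sizes match. For $T\in\mc T$ put
\[
|T|=\sup_{j\in\mathbb N}\ \lim\ \norm{T|_{\Gamma_{\lfloor p/2\rfloor+j}}} .
\]
Lemma~\ref{Lemma:Decoupling} and Proposition~\ref{Prop:Strong} give
\begin{equation}\label{Eq:Op-bound}
|\Op_I(K)|\le C_k\norm{K[\{0\}\cup I]} .
\end{equation}
Each element of $\mc T$ changes degrees by a bounded amount, so $|\cdot|$ is a $C^*$-seminorm. Finitely many rectangular operators can always be placed in one square block matrix, so $C^*$-algebra facts apply to it. We write $T\approx T'$ if $|T-T'|=0$.

\subsection{A Haagerup inequality}
We allow the variables to be divided into finitely many classes, each carrying a positive integer weight. Unless stated otherwise, all weights are $1$. Let $\mc T_{r,s}$ be spanned by those $\Op_I(K)$ for which each leg of $K$ is supported in one class, the creation legs have total weight $r$, and the annihilation legs have total weight $s$. We say that these operators have \emph{type} $(r,s)$. Level $j$ is the span of the Hermite polynomials of weighted degree $j$. We denote by $|T|_j\le|T|$ the limit of the norm of $T$ on the levels at most $j$.

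\begin{Lemma}\label{Lemma:Product}
Up to $\approx$, we have $\mc T_{r,s}\mc T_{r',s'}\subset\mc T_{r+(r'-s)_+,\ s'+(s-r')_+}$. If $M,K$ are tame and symmetric of orders $j\le k$, then
\[
V(M)^*V(K)\approx\frac{k!}{(k-j)!}\,V(M^*K),\qquad\text{where } (M^*K)_{\mathbf j}=\sum_\bi M_\bi^*K_{\bi\mathbf j}.
\]
\end{Lemma}

\begin{proof}
Consider a term in Wick's theorem that leaves unpaired both an annihilation leg of the first factor and a creation leg of the second. It has seminorm zero by \eqref{Eq:Crossing} and Lemma~\ref{Lemma:Decoupling}. The other terms have the stated form, since pairing legs from different classes gives zero.
\end{proof}

\begin{Prop}\label{Prop:Haagerup}
If $T=\sum T_{r,s}$ with $T_{r,s}\in\mc T_{r,s}$, then $|T_{r,s}|\le2|T|_s$.
\end{Prop}

\begin{proof}
First let $T\in\mc T_{j,j}$. Group its terms by the numbers of creation and annihilation legs in each class, and symmetrize each kernel over the legs of the same kind and class. Each flattening $K[\{0\}\cup I]$ then appears, multiplied by a number at least $1$, as a block of $T$ on level $j$. So \eqref{Eq:Op-bound} gives $|T|\le C_j|T|_j$.

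Next let $\mc D_s=\sum_{j\le s}\mc T_{j,j}$. On the levels at most $j$, only the components of types $(i,i)$ with $i\le j$ act. Induction on $j$ therefore gives $|T|\le C_s'|T|_s$ for all $T\in\mc D_s$. By Lemma~\ref{Lemma:Product}, $\mc D_s$ is a $*$-algebra up to $\approx$, and its elements preserve levels. Applying the last inequality to $(T^*T)^m$ and letting $m\to\infty$, we get
\begin{equation}\label{Eq:Isometric}
|T|=|T|_s\qquad(T\in\mc D_s).
\end{equation}

Now take a general $T$, and put $T'=\sum_{j\ge0}T_{r-j,s-j}$. Up to $\approx$, we have $T'^*T'\in\mc D_s$, so $|T'|=|T'|_s$ by \eqref{Eq:Isometric}. On the levels at most $s$, the operator $T'$ is the part of $T$ that raises the level by exactly $r-s$. This part is a Fourier coefficient of $T$ under conjugation by the unitary group generated by the level. Hence $|T'|\le|T|_s$. The same bound holds for $T''=\sum_{j\ge1}T_{r-j,s-j}$, and $T_{r,s}=T'-T''$.
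\end{proof}

\begin{Cor}\label{Cor:Low}
For every $T\in\mc T$, we have $|T|=\sup_j|T|_j$.
\end{Cor}

\begin{proof}
Suppose that $T$ involves only types with $r,s\le D$. Then $(T^*T)^k$ involves only types with $r,s\le2kD$. So
\[
|T|^{2k}\le2(2kD+1)^2\,|(T^*T)^k|_{2kD}\le2(2kD+1)^2\,|T|_{5kD}^{2k}.
\]
Take $2k$-th roots and let $k\to\infty$.
\end{proof}

\subsection{Norms of random matrices}

\begin{Prop}\label{Prop:Random}
Let $Y$ be a tame chaos. Then $\E\bigl|\norm{Y}-|Y|\bigr|\to0$. If $Y$ is square, the variance of its normalized trace tends to $0$.
\end{Prop}

\begin{proof}
Let $Y$ have degree at most $D\geq 1$, and put $k=\lfloor p/4D\rfloor$. Summing over basis vectors $e$,
\[
\E\norm{Y}^{2k}\le\sum_e\langle e\otimes1,(Y^*Y)^k\,e\otimes1\rangle\le O(d)\,(|Y|+o(1))^{2k}.
\]
Since $k/\log2d\to\infty$, we get $\lim\E\norm{Y}\le|Y|$.

Let $\nabla Y$ be the matrix whose $i$-th row lists all the entries of $\partial_iY$. In each of its normal-ordered terms, the outputs are one Gaussian leg together with the creation legs. This is an inner set. By Lemma~\ref{Lemma:Decoupling}, both $\nabla Y$ and its adjoint have norm $o(1)$ on $\Gamma_{\lfloor p/2\rfloor}$. The computation above, now with $O(d^2)$ columns, shows that $\norm{\nabla Y}\to0$ in $L^4$.

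The gradients of $\norm{Y}$ and of the normalized trace of $Y$ are bounded by $\norm{\nabla Y}$. The Gaussian Poincar\'e inequality $\norm{F-\E F}_{L^4}\le C\norm{\nabla F}_{L^4}$ \cite{Pisier} shows that both variables, after centering, tend to $0$ in $L^4$.

Finally, let $\xi$ be a vector-valued polynomial of degree at most $j$ with $\norm{\xi}_{L^2}=1$. Hypercontractivity gives $\norm{\xi}_{L^4}\le3^{j/2}$, so
\[
\norm{Y\xi}_{L^2}\le\E\norm{Y}+3^{j/2}\,\bigl\|\,\norm{Y}-\E\norm{Y}\,\bigr\|_{L^4}.
\]
Thus $|Y|_j\le\lim\E\norm{Y}$ for every $j$, and Corollary~\ref{Cor:Low} completes the proof.
\end{proof}

\subsection{A comparison principle}
For a sequence of operators with matrix coefficients on the full Fock space, we write $|T|=\lim\norm{T}$ and $\E T=(\mathrm{id}\otimes\tau)T$. We call $T$ and $T'$ \emph{$\varepsilon$-close} if $\bigl||T|-|T'|\bigr|\le\varepsilon$ and $\norm{\E T-\E T'}\le\varepsilon$.

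\begin{Prop}\label{Prop:Comparison}
Let $A$ be a tame kernel of order $q\ge1$, and $V=V(A)$. Let $P(V)$ be a sum of words in $V$, $V^*$, and elements of $\mc T$ of types $(r,s)$ with $r,s<q$.
\begin{enumerate}
\item[(a)] For $\varepsilon,c>0$, there are $\delta>0$, a finite set $\mc M$ of tame kernels of orders in $[q-1]$, and a finite set $\mc B$ of bounded deterministic matrices, with the following property. Let $V'\in\mc T_{q,0}$, where $V'$ may involve new variables of any weights. Suppose that $|V'|\le c$ and
\[
|V(M)^*(V'-V)|\le\delta\quad(M\in\mc M),\qquad|V'^*bV'-V^*bV|\le\delta\quad(b\in\mc B).
\]
Then $P(V')$ and $P(V)$ are $\varepsilon$-close.
\item[(b)] If $q=1$ and $V'=\sum_iA_i\otimes\ell_i$, then $P(V')$ and $P(V)$ are $0$-close.
\end{enumerate}
\end{Prop}

\begin{proof}
(a) Call $V(M)$ \emph{short} if $M$ is tame of order less than $q$; order $0$ is allowed. By Lemma~\ref{Lemma:Tame}(b) and \eqref{Eq:Op-bound}, each letter of $P$ other than $V$ and $V^*$ is approximated arbitrarily well by a sum of products $V(M_1)V(M_2)^*$ of short operators. Since $|V'|\le c$, we may assume that all letters are $V$, short operators, or their adjoints.

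Suppose that a word contains a subword $C^*bC'$, where each of $C,C'$ is either $V$ or short of positive order, and $b$ is a product of letters of order $0$. By Lemma~\ref{Lemma:Product}, this subword can be replaced, up to $\approx$, by one short operator or the adjoint of one. The replacement lowers the number of letters of positive order. So finitely many steps bring the word to the form $C_1C_2^*$, where $C_1,C_2$ are products of short operators and copies of $V$.

Apply the same replacements, with the same short operators, to the word with $V'$ in place of $V$. The subwords affected by the change are $V(b^*M)^*V'$, its adjoint, and $V'^*bV'$. So if $\mc M$ and $\mc B$ contain the finitely many $b^*M$ and $b$ that occur, the error is $O(\delta)$. The implied constant depends on the word and on $c$, but not on $V'$.

Put $T=P(V)$ and $T'=P(V')$, and let $D$ bound the total order of the words in $P$. Reducing the words of $T$ gives $\norm{\E T-\E T'}=O(\delta)$, because $\E[C_1C_2^*]=0$ unless both factors are deterministic. Next fix $k$ and reduce the words of $(T^*T)^k$. We get
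\[
(T^*T)^k\approx\sum_{r,s\le2kD}T_{r,s},\qquad(T'^*T')^k=\sum_{r,s\le2kD}T'_{r,s}+O(\delta).
\]
Here $T_{r,s}=C_1C_2^*$, where $C_1$ and $C_2$ are now finite rows of words of types $(r,0)$ and $(s,0)$. The operator $T'_{r,s}=C_1'C_2'^*$ is formed from the same words with $V'$.

The entries of $C_i^*C_i$ reduce to deterministic matrices. After enlarging $\mc M$ and $\mc B$, the entries of $C_i'^*C_i'$ are within $O(\delta)$ of the same matrices. In a $C^*$-algebra,
\[
|C_1C_2^*|=\bigl|(C_1^*C_1)^{1/2}(C_2^*C_2)^{1/2}\bigr| .
\]
Hence $|T'_{r,s}|=|T_{r,s}|+O(\sqrt\delta)$. The triangle inequality and Proposition~\ref{Prop:Haagerup} now give
\[
|T'|^{2k}\le2(2kD+1)^2|T|^{2k}+O(\sqrt\delta),
\]
and the same with $T$ and $T'$ exchanged. Both $|T|$ and $|T'|$ are bounded in terms of $P$ and $c$. Choose $k$ large, and then $\delta$ small.

(b) Now all short operators are deterministic, and $V^*bV\approx\sum_iA_i^*bA_i=V'^*bV'$. The argument above applies with $\delta=0$. On the free side, \eqref{Eq:Free-Haagerup} takes the place of Proposition~\ref{Prop:Haagerup}.
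\end{proof}

\section{The regularity lemma}\label{Sec:Regularity}

In this section $q\ge2$, and $A$ is a tame symmetric kernel of order $q$ with $A^*=A$. The letter $C$ denotes constants depending only on $q$ and $\lim\sigma(A)$.

\begin{Defn}
A kernel of order $q$ is \emph{decomposable} if it is the symmetrization of a finite sum of products $M\cdot M'$ of tame kernels of positive orders. We call the $M$'s its left factors.
\end{Defn}

Decomposable kernels are closed under adjoints. Since creation operators commute, a decomposable $B$ satisfies $V(B)=\sum V(M)V(M')$.

The next lemma removes a decomposable part from $A$, so that the remainder is almost annihilated by a prescribed family of lower-order operators. It is essential that the bound in (a) does not depend on that family.

\begin{Lemma}\label{Lemma:Regularity}
Let $\mc M$ be a finite set of tame kernels of orders in $[q-1]$, with the same row space as $A$, and let $0<\delta\le1$. There is a self-adjoint decomposable kernel $B$, involving only the variables of $A$, such that
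\begin{enumerate}
\item[(a)] $\sigma(A-B)\le C$;
\item[(b)] $\norm{A-B}_r\le\delta$ for $0<r<q$;
\item[(c)] $|V(M)^*V(A-B)|\le\delta$ for all $M\in\mc M$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By Lemma~\ref{Lemma:Product}, we may symmetrize each $M\in\mc M$ and restrict it to the variables of $A$. Let $\eta>0$ be a parameter, to be chosen last.

\emph{Step 1: the middle flattenings.} Let $R$ be tame and symmetric of order $q$, and $0<s<q$. Let $K=\Pi R$ be as in Lemma~\ref{Lemma:Tame}(b). It is symmetric in the legs $[s]$, and in the legs $[q]\setminus[s]$. It also equals $R\Pi'$, for a projection $\Pi'$ acting on the legs $s+1,\dots,q+1$.

Let $I\subset[q]$. If $I\supset[s]$ or $I\subset[s]$, then $\Pi$ or $\Pi'$ acts on one side of the flattening, so $\norm{K[\{0\}\cup I]}\le\norm{R}_{|I|}$. Otherwise $\norm{K[\{0\}\cup I]}\to0$, by \eqref{Eq:Crossing} applied to $K=M\cdot M'$.

Let $K'$ be $\binom qs$ times the symmetrization of $K$. It is decomposable, and it is the sum of one copy of $K$ for each $s$-element subset of $[q]$. Distinct such subsets are incomparable, so only $K$ itself contributes to the $s$-th flattening of $K'$. Therefore
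\[
\norm{R-K'}_s\le\eta,\qquad\norm{R-K'}_r\le(1+2^q)\norm{R}_r\quad(0\le r\le q).
\]
Starting from $A$, do this for $s=1,\dots,q-1$ in turn, and take the self-adjoint part of the result. We obtain a self-adjoint $R$ such that $A-R$ is decomposable and
\begin{equation}\label{Eq:Step1}
\sigma(R)\le C,\qquad\norm{R}_r\le C\eta\quad(0<r<q).
\end{equation}

\emph{Step 2: the row side.} For a tame symmetric $K$ of order $q$, let $\Theta K$ be the symmetrization of $\sum_{M\in\mc M}M\cdot(M^*K)$. It is decomposable. If $M$ has order $j$, write $\hat M=M[\{0,\dots,j\}]$. Then $\Theta$ acts on $K[\{0,\dots,q\}]$ as left multiplication by a positive operator, namely the compression of $\sum_M\hat M\hat M^*\otimes1$ to symmetric tensors. Choose a constant $c>\lim\sum_M\norm{\hat M}^2$. By Lemma~\ref{Lemma:Product} and \eqref{Eq:Op-bound},
\begin{equation}\label{Eq:Theta}
|V(M)^*V(K)|\le C\norm{\Theta^{1/2}K[\{0,\dots,q\}]}\qquad(M\in\mc M).
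\end{equation}

We claim that
\begin{equation}\label{Eq:One-sided}
\max_{0\le r<q}\norm{\Theta K}_r\le C_{\mc M}\max_{0<r<q}\norm{K}_r ,
\end{equation}
where $C_{\mc M}$ depends only on $\mc M$ and $q$. Indeed, consider the flattening of $M\cdot(M^*K)$ with outputs $\{0\}\cup I$, where $I\subsetneq[q]$. Put $I'=I\setminus[j]$. If $I'\ne[q]\setminus[j]$, then Lemma~\ref{Lemma:Contraction} bounds its norm by $\sigma(M)\norm{\hat M}\norm{K}_{j+|I'|}$, and $0<j+|I'|<q$. If $I'=[q]\setminus[j]$, then $I$ omits a leg of $M$ and contains a leg of $M^*K$, so the norm tends to $0$ by \eqref{Eq:Crossing}. This proves the claim.

Put $R'=(1-\Theta/c)^mR$ and $E=R-R'$. Then $E$ is a linear combination of $\Theta R,\dots,\Theta^mR$, so it is decomposable. By \eqref{Eq:Step1} and \eqref{Eq:One-sided},
\begin{equation}\label{Eq:E}
\norm{E}_r\le C_{\mc M,m}\,\eta\qquad(0\le r<q),
\end{equation}
with a constant independent of $\eta$. Also $\norm{R'}_q\le\norm{R}_q\le C$. Since $x(1-x)^{2m}\le1/m$ on $[0,1]$, \eqref{Eq:Theta} gives $|V(M)^*V(R')|\le C\sqrt{c/m}$. Choose $m$ so that this is at most $\delta/2$. This choice does not depend on $\eta$.

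\emph{Step 3: the column side.} Let $B=(A-R)+E+E^*$. It is self-adjoint and decomposable, and
\[
A-B=R-E-E^*=R'-E^* .
\]
By \eqref{Eq:E}, $\norm{E^*}_r\le C_{\mc M,m}\eta$ for $0<r\le q$. Take $\eta$ small. Then (b) follows from the first expression for $A-B$. Part (c) and the bound on $\norm{A-B}_q$ follow from the second, together with \eqref{Eq:Op-bound}. Finally, $\norm{A-B}_0=\norm{A-B}_q$ by self-adjointness.
\end{proof}

The remainder $A-B$ need not be orthogonal to $B$. We correct this by iterating the lemma and using a second copy of the variables.

\begin{Prop}\label{Prop:Splitting}
Let $\mc M$ be as above, $\mc B$ a finite set of bounded deterministic matrices, and $\delta>0$. There are tame, symmetric, self-adjoint kernels $Z$ and $R$, in the variables of $A$ and one new copy of them, such that $A=Z+R$, $Z$ is decomposable, and
\begin{enumerate}
\item[(a)] $\sigma(Z),\sigma(R)\le C$, and $\norm{R}_r\le\delta$ for $0<r<q$;
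\item[(b)] $|V(M)^*V(R)|\le\delta$ for all $M\in\mc M$;
\item[(c)] $|V(Z)^*b\,V(R)|\le\delta$ for all $b\in\mc B$.
\end{enumerate}
\end{Prop}

\begin{proof}
We may assume that $\mc B$ consists of matrices of norm at most $1$, contains $1$, and is closed under adjoints. Let $L$ be a large integer and $\eta=L^{-3}$.

Construct $B_1,\dots,B_L$ successively by Lemma~\ref{Lemma:Regularity}, and put $R_k=A-B_k$. At stage $k$, use the family consisting of $\mc M$ and all $bM$, where $b\in\mc B$ and $M$ is a left factor of some $B_j$ with $j<k$. Taking the accuracy at stage $k$ small enough, we ensure that $\sigma(R_k)\le C$ and
\begin{equation}\label{Eq:Stages}
\norm{R_k}_r\le\eta,\qquad|V(M)^*V(R_k)|\le\eta,\qquad|V(B_j)^*b\,V(R_k)|\le\eta
\end{equation}
for $0<r<q$, $M\in\mc M$, $b\in\mc B$ and $j<k$.

Set $B_0=0$, $R_0=A$ and $R_{L+1}=0$. For $1\le k\le L+1$, let $D_k=R_{k-1}-R_k$ and $V_k=V(D_k)$. Then $\sum_kD_k=A$ and $|V_k|\le C$. For $k\le L$, the kernel $D_k=B_k-B_{k-1}$ is decomposable. So \eqref{Eq:Stages} gives
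\begin{equation}\label{Eq:Tridiagonal}
|V_k^*bV_l|\le4\eta\qquad(|k-l|\ge2,\ b\in\mc B).
\end{equation}

Let $\tilde D_k$ be $D_k$ written in the new copy of the variables. Put $\theta_k=\frac{\pi(k-1)}{2L}$, $c_k=\cos\theta_k$, $s_k=\sin\theta_k$, and
\[
Z=\sum_{k=1}^{L+1}\bigl(c_k^2D_k+c_ks_k\tilde D_k\bigr),\qquad
R=\sum_{k=1}^{L+1}\bigl(s_k^2D_k-c_ks_k\tilde D_k\bigr).
\]
Then $A=Z+R$. Since $c_{L+1}=0$, the kernel $Z$ is decomposable. Summation by parts writes $Z$ as a combination of the $B_k$ and their copies, with coefficients of bounded total size. So $\sigma(Z),\sigma(R)\le C$.

Since $s_1=0$, the kernel $R$ involves only $R_1,\dots,R_L$ and their copies. Also $V(M)^*V(\tilde D_k)\approx0$ for $M\in\mc M$, by Lemma~\ref{Lemma:Product}. So the remaining quantities in (a) and (b) are $O(L\eta)$.

For (c), Lemma~\ref{Lemma:Product} shows that
\[
V(Z)^*b\,V(R)\approx\sum_{k,l}\bigl(c_k^2s_l^2-c_ks_kc_ls_l\bigr)V_k^*bV_l=\sum_{k,l}c_ks_l\sin(\theta_l-\theta_k)\,V_k^*bV_l .
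\]
The diagonal terms vanish. The terms with $|k-l|\ge2$ contribute $O(L^2\eta)$. Since $c_k$ and $s_k$ change by $O(1/L)$ from one index to the next, we are left with
\begin{equation}\label{Eq:Current}
\sin\Bigl(\frac{\pi}{2L}\Bigr)\sum_{k=1}^Lc_ks_k\Delta_k+O(1/L),\qquad\Delta_k=V_k^*bV_{k+1}-V_{k+1}^*bV_k .
\end{equation}

We claim that $|\sum_{k\le j}\Delta_k|\le C\sqrt L$ for every $j\le L$. For real $t$, put $S_t=\sum_{k\le j+1}e^{itk}V_k$. Then $S_0=V(A-R_{j+1})$, so $|S_0|\le C$. By \eqref{Eq:Tridiagonal},
\[
S_t^*bS_t=S_0^*bS_0+(e^{it}-1)\sum_{k\le j}V_k^*bV_{k+1}+(e^{-it}-1)\sum_{k\le j}V_{k+1}^*bV_k+O(L^2\eta).
\]
Take $t=L^{-1/2}$. Adding the identities for $t$ and $-t$ with $b=1$, we get
\[
|S_t^*S_t+S_{-t}^*S_{-t}|\le C(1+Lt^2),
\]
so $|S_{\pm t}|\le C$. Subtracting the two identities for a general $b$, we get $|2\sin(t)\sum_{k\le j}\Delta_k|\le C$. This is the claim.

The sequence $c_ks_k$ has bounded variation. So summation by parts shows that \eqref{Eq:Current} is $O(L^{-1/2})$. It remains to take $L$ large.
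\end{proof}

\section{The free model}\label{Sec:Model}

In the next proposition, $*$-polynomials may have bounded deterministic matrices as coefficients. Two families are called \emph{$(\mc P,\varepsilon)$-close} if the values on them of each $P\in\mc P$ are $\varepsilon$-close.

\begin{Prop}\label{Prop:Induction}
Let $X=(X_a)$ be a finite family of tame chaoses of degrees at most $q_a\ge1$, and let $q=\max_a q_a$. Let $G$ be a finite family of tame chaoses of degree at most $1$, in a disjoint set of variables. Let $\mc P$ be a finite set of $*$-polynomials, and $\varepsilon>0$.

Then there is a finite family $Y$ of tame chaoses of degree at most $q$, not involving the variables of $G$, with the following properties. Each $X_a=Q_a(Y)$ is a sum of products of at most $q_a$ members of $Y$, and the families $(X,G)$ and $(Q(Y^{\fr}),G^{\fr})$ are $(\mc P,\varepsilon)$-close.
\end{Prop}

\begin{proof}
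We use induction on $q$. Any finite family of chaoses, together with their adjoints, can be placed as blocks in one self-adjoint chaos. So for $q=1$ we take $Y=X$ and apply Proposition~\ref{Prop:Comparison}(b).

Let $q\ge2$. Place the parts of order $q$ of the $X_a$ in one self-adjoint symmetric kernel $A$. Thus $X_a=X_a^0+b_aW(A)b_a'$, where $X_a^0$ has degree less than $q$ and $b_a,b_a'$ are deterministic. We take $b_a=0$ if $q_a<q$. With $V=V(A)$, the operator $W(A)$ is the sum of $V+V^*$ and of mixed terms of types $(r,q-r)$, $0<r<q$. So each $P(X,G)$ has the form considered in Proposition~\ref{Prop:Comparison}. That proposition, applied to all $P\in\mc P$ with a constant $c$ specified below, provides $\mc M$, $\mc B$ and an accuracy. We may assume that $\mc B$ is closed under adjoints.

Let $A=Z+R$ be given by Proposition~\ref{Prop:Splitting} for these $\mc M,\mc B$ and a small $\delta$. Let $G_R=W(R)^G$, written in new variables, to which we give weight $q$. Let $V_R$ be its creation part, and
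\[
V'=V(Z)+V_R\in\mc T_{q,0}.
\]
By Proposition~\ref{Prop:Splitting}(a), $|V'|\le c$ for a constant $c$ depending only on $q$ and $\lim\sigma(A)$. By Lemma~\ref{Lemma:Product}, for $M\in\mc M$ and $b\in\mc B$,
\[
V(M)^*V_R\approx0,\qquad V(Z)^*bV_R\approx0,\qquad V_R^*bV_R\approx q!\sum_\bi R_\bi^*bR_\bi\approx V(R)^*bV(R).
\]
Together with parts (b) and (c) of Proposition~\ref{Prop:Splitting}, this gives
\[
|V(M)^*(V'-V)|\le\delta,\qquad|V'^*bV'-V^*bV|\le2\delta .
\]
The mixed terms of $W(Z)$ and of $W(A)$ differ by $O(\delta)$, by Proposition~\ref{Prop:Splitting}(a) and \eqref{Eq:Op-bound}. So for small $\delta$, the family $(X,G)$ is $(\mc P,\varepsilon/2)$-close to $(X',G)$, where
\[
X_a'=X_a^0+b_aW(Z)b_a'+b_aG_Rb_a' .
\]
We now reset all weights to $1$. This does not affect $|\cdot|$.

Since $Z$ is decomposable, Wick's theorem gives $W(Z)=\sum W(M)W(M')$ plus a tame chaos of lower degree. In each product the two orders are positive and add up to $q$. Hence
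\[
X_a^0+b_aW(Z)b_a'=Q_a^\flat(X^\flat)
\]
for a finite family $X^\flat$ of tame chaoses of degree less than $q$. Here $Q_a^\flat$ is a sum of products, and in each product the degree bounds of the factors add up to at most $q_a$. The family $X^\flat$ does not involve the variables of $G$ or of $G_R$.

Apply the induction hypothesis to $X^\flat$, the degree one family $(G,G_R)$, the polynomials obtained by substituting the expressions for $X'$ into $\mc P$, and $\varepsilon/2$. It yields a family $Y^\flat$ of degree less than $q$. Let $Y$ consist of $Y^\flat$ and the matrices $b_aW(R)b_a'$. Since
\[
X_a=Q_a^\flat(X^\flat)+b_aW(R)b_a'
\]
holds exactly, each $X_a$ is a sum of products of at most $q_a$ members of $Y$.

The entries of $W(R)$ lie in the $q$-th homogeneous chaos, so they are orthogonal to the entries of $Y^\flat$ and $G$. So are the entries of $G_R$, by independence. Therefore $(Y^\flat,W(R),G)$ and $(Y^\flat,G_R,G)$ have the same means and covariance, and hence the same free equivalent. This completes the induction.
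\end{proof}

We now leave the setting of sequences.

\begin{Thm}[Gaussian equivalence]\label{Thm:Main}
Let $q,m\ge1$ and $\varepsilon>0$, and let $\mc P$ be a finite set of $*$-polynomials in $m$ non-commuting variables. There are $\delta>0$ and $C<\infty$, depending only on these data, with the following property. Let $X_1,\dots,X_m$ be $d\times d$ chaoses of degree at most $q$, in any number of variables, with
\[
\sigma(X_a)\le1,\qquad v(X_a)\le\delta\,(\log2d)^{-q/2}.
\]
After adjoining finitely many independent Gaussian variables, there are rectangular chaoses $Y_{a,j}$, of degree at most $q$ and of size at most $Cd$, such that
\[
X_a=Y_{a,1}Y_{a,2}\cdots Y_{a,q}.
\]
The products $\hat X_a=Y_{a,1}^{\fr}\cdots Y_{a,q}^{\fr}$ and $\tilde X_a=Y_{a,1}^{G}\cdots Y_{a,q}^{G}$ satisfy the following.
\begin{enumerate}
\item[(a)] For every $P\in\mc P$,
\[
\E\bigl|\,\norm{P(X)}-\norm{P(\hat X)}\,\bigr|\le\varepsilon,\qquad\norm{\E P(X)-(\mathrm{id}\otimes\tau)P(\hat X)}\le\varepsilon .
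\]
\item[(b)] If $X_a$ is self-adjoint, then so are $\hat X_a$ and $\tilde X_a$. In that case, with probability at least $1-\varepsilon$, the spectra of $X_a$ and $\hat X_a$ are within Hausdorff distance $\varepsilon$, and the eigenvalue distribution of $X_a$ is within L\'evy distance $\varepsilon$ of the distribution of $\hat X_a$ under $\mathrm{tr}\otimes\tau$.
\item[(c)] The estimates in (a) and (b) also hold with $\tilde X$ in place of $X$.
\end{enumerate}
\end{Thm}

\begin{proof}
Suppose not. For each $N$, choose a counterexample for $\delta=1/N$ and $C=N$, and put $p=\lceil N^{1/q}\log2d\rceil$. By \eqref{Eq:u-v}, the resulting sequences $X_a$ are tame. Along the ultrafilter, the set of indices $a$ with $X_a$ self-adjoint is constant. By \eqref{Eq:Op-bound}, there is $c_0$ depending only on $q$ such that $|X_a|\le c_0-1$.

Enlarge $\mc P$ by adjoining, for each $a$, the polynomials
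\[
x_a-x_a^*,\qquad x_a^k\quad(1\le k\le k_0),\qquad4c_0^2-(x_a-z)^2\quad(z\in\mc Z).
\]
Here $k_0$ is large and $\mc Z$ is a fine finite net in $[-c_0,c_0]$. Apply Proposition~\ref{Prop:Induction} with $G$ empty and a small accuracy $\varepsilon'$.

If $X_a$ is self-adjoint, then $|Q_a(Y^{\fr})-Q_a(Y^{\fr})^*|\le\varepsilon'$. Replace $Q_a$ by $(Q_a+Q_a^*)/2$, adjoining adjoints to $Y$. This preserves the identity $X_a=Q_a(Y)$. It changes the values of the polynomials on the free side by $O(\varepsilon')$, since all the norms involved are at most $c_0$.

A sum of products of at most $q$ matrices is a product of exactly $q$ block matrices. For $q\ge2$ these are a row, then $q-2$ diagonal matrices, then a column, with short products padded by identities. Forming block matrices commutes with passing to Gaussian or free equivalents. This defines the $Y_{a,j}$, and their sizes are $O(d)$.

By Proposition~\ref{Prop:Random}, the quantities in (a) are $O(\varepsilon')$ in the limit. For a self-adjoint $T$ with $\norm{T}\le c_0$ and $z\in\mc Z$,
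\[
\norm{4c_0^2-(T-z)^2}=4c_0^2-\mathrm{dist}(z,\mathrm{sp}(T))^2 .
\]
So with probability tending to $1$, the distance functions to the spectra of $X_a$ and $\hat X_a$ agree on $\mc Z$ up to $O(\sqrt{\varepsilon'})$. This bounds the Hausdorff distance. By Proposition~\ref{Prop:Random} again, the first $k_0$ moments of the two distributions agree up to $O(\varepsilon')$. Both distributions are supported in $[-c_0,c_0]$, so this bounds the L\'evy distance.

Finally, $Y^G$ is a tame family of degree at most $1$ whose free equivalent is $Y^{\fr}$. By Proposition~\ref{Prop:Comparison}(b), $P(\tilde X)$ and $P(\hat X)$ are $0$-close for every $P$. So the same argument gives (c).

For suitable $k_0$, $\mc Z$ and $\varepsilon'$, the conclusion of the theorem therefore holds for all $N$ in a set belonging to the ultrafilter, with one fixed $C$. This contradicts the choice of the counterexamples.
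\end{proof}

\begin{Remark}
Each $\hat X_a$ is a polynomial of degree at most $q$ in free semicircular elements, with $d\times d$ coefficients. In other words, it is a matrix-valued Wigner chaos. By the standard linearization \cite{HMS}, a self-adjoint $\hat X_a$ is a Schur complement of an operator-valued semicircular element (with non-zero mean) of size $O(d)$. So its distribution and spectrum are determined by a matrix Dyson equation of that size \cite{HRS}. The factors are built from the kernels of $X$ by contractions and truncated singular value decompositions. No information about the spectrum of $X$ enters the construction.
\end{Remark}

\begin{Remark}
The scale $(\log d)^{-q/2}$ is where the norm stops being controlled by the flattenings. Let $X$ be diagonal with entries $(\log d)^{-q/2}:\!g_i^q\!:$ for $i\le d$. Then $\sigma(X)=v(X)=(\log d)^{-q/2}$, while $\norm{X}\to2^{q/2}$ in probability. For matrices satisfying the hypothesis of Theorem~\ref{Thm:Main} with $\delta\to0$, by contrast, \eqref{Eq:Op-bound} and Proposition~\ref{Prop:Random} give $\E\norm{X}\le C_q\sigma(X)+o(1)$.
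\end{Remark}

\section{Hermite trace polynomials}\label{Sec:Hermite}

Let $\mc H$ be a real Hilbert space with orthonormal basis $(e_i)$. Let $X(h)$, $h\in\mc H$, be the $N\times N$ Hermitian Gaussian process with $\E[X(f)X(h)]=\langle f,h\rangle I_N$. For $F$ in the complexification of $\mc H^{\otimes k}$, put
\[
H_N(F)=\sum_\bi F(\bi):\!X(e_{i_1})\cdots X(e_{i_k})\!:,\qquad
U(F)=\sum_{r=0}^k\sum_\bi F(\bi)\,\ell_{i_1}\cdots\ell_{i_r}\ell_{i_{r+1}}^*\cdots\ell_{i_k}^* ,
\]
where the Wick product is taken entry by entry. By \cite{AB}, $H_N(F)$ is the Hermite trace polynomial of the cycle $(0\,1\dots k)$. For $\mc H=L^2(\mathbb R_+)$ it is the multiple integral of $F$ against the Hermitian Brownian motion, and $U(F)$ is the multiple Wigner integral of $F$. For a finite sequence $F=(F_0,\dots,F_q)$ with $F_k$ of order $k$, we write $H_N(F)=\sum_kH_N(F_k)$, and similarly for $U$.

For these matrices the free model is explicit. For fixed kernels of finite rank, the convergence below follows from \cite{HT}. The point here is that the kernels are arbitrary and may depend on $N$.

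\begin{Thm}\label{Thm:Hermite}
Fix $q,m$ and a $*$-polynomial $P$. As $N\to\infty$,
\[
\sup\ \E\Bigl|\,\norm{P(H_N(F^1),\dots,H_N(F^m))}-\norm{P(U(F^1),\dots,U(F^m))}\,\Bigr|\to0 .
\]
The supremum is over all $F^a=(F^a_0,\dots,F^a_q)$ with $\norm{F^a_k}_2\le1$.
\end{Thm}

\begin{proof}
For fixed $N$, both terms are continuous in the kernels. So it suffices to treat an arbitrary sequence of finitely supported kernels, along an arbitrary free ultrafilter. Take $d=N$ and $p=\lceil(\log2N)^2\rceil$.

Let $(E_\beta)$ be a Hilbert--Schmidt orthonormal basis of the Hermitian matrices, so that $X(e_i)=N^{-1/2}\sum_\beta E_\beta g_{\beta,i}$. For $F$ of order $k$, we have $H_N(F)=W(A)$, where $A$ has entries $N^{-k/2}E_{\beta_1}\cdots E_{\beta_k}F(\bi)$. Pass to matrix units by a unitary change of basis on each Gaussian leg. Then $E_{\beta_1}\cdots E_{\beta_k}$ becomes a product of $k+1$ Kronecker deltas, joining consecutive legs. In a flattening, a delta contributes $1$ to the norm if its ends are on opposite sides, and $\sqrt N$ otherwise. Hence
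\[
\norm{A[S]}\le N^{(1-c(S))/2}\norm{F}_2 ,
\]
where $c(S)$ is the number of $t$ such that exactly one of $t,t+1$ lies in $S$.

So $\sigma(A)\le1$ and $v(A)\le N^{-1/2}$, and $A$ is tame. By \eqref{Eq:Op-bound}, $\Op_I(A)\approx0$ unless $I$ is an initial segment. Therefore
\begin{equation}\label{Eq:Planar}
H_N(F)\approx\sum_{r=0}^k\sum_\bi F(\bi)\,c_{i_1}\cdots c_{i_r}c_{i_{r+1}}^*\cdots c_{i_k}^*,\qquad c_i=N^{-1/2}\sum_\beta E_\beta\otimes a_{\beta,i}^* .
\end{equation}

Let $\mc K_j$ be level $j$ of $\C^N\otimes\Gamma$. The row $c=(c_i)_i$ maps $\mc H\otimes\mc K_j$ to $\mc K_{j+1}$. Since $\sum_\beta E_\beta^2=N$,
\[
c_i^*c_{i'}=\delta_{ii'}+N^{-1}\sum_{\beta,\beta'}E_\beta E_{\beta'}\otimes a_{\beta',i'}^*a_{\beta,i}.
\]
The matrix $\sum e_{\beta'}e_\beta^T\otimes E_\beta E_{\beta'}$ has norm at most $1$ by Lemma~\ref{Lemma:Contraction}, because the inner flattening of $(E_\beta)$ is unitary. The indices $i,i'$ are only permuted. So $\norm{c^*c-1}\le j/N$ on $\mc H\otimes\mc K_j$, and there $c$ is within $j/N$ of an isometry $\tilde c$.

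Let $\mc W_0=\C^N$, and let $\mc W_{j+1}$ be the orthogonal complement in $\mc K_{j+1}$ of the range of $\tilde c$. On any bounded range of levels, $\tilde c$ identifies $\mc K_j$ with $\bigoplus_{l\le j}\mc H^{\otimes(j-l)}\otimes\mc W_l$, and $\tilde c_i$ with $\ell_i\otimes1$.

Each summand in \eqref{Eq:Planar} is a composition of $r$ amplifications of $c$, a flattening of $F$, and $k-r$ amplifications of $c^*$. On bounded levels, replacing $c$ by $\tilde c$ therefore changes it by $O(1/N)$, and turns the right-hand side of \eqref{Eq:Planar} into $U(F)\otimes1$. It follows that for each fixed $j$,
\[
|P(H_N(F^1),\dots,H_N(F^m))|_j=\lim\ \norm{P(U(F^1),\dots,U(F^m))|_{\text{levels}\le j}} .
\]
Let $j\to\infty$. The left-hand side tends to $|P(H_N(F^1),\dots,H_N(F^m))|$ by Corollary~\ref{Cor:Low}. The right-hand side tends to $\lim\norm{P(U(F^1),\dots,U(F^m))}$, by the proof of that corollary with \eqref{Eq:Free-Haagerup} in place of Proposition~\ref{Prop:Haagerup}. Proposition~\ref{Prop:Random} finishes the proof.
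\end{proof}

\begin{Remark}
Hermite trace polynomials of permutations with further cycles, taken with the un-normalized trace as in \cite{AB}, do not satisfy the hypothesis of Theorem~\ref{Thm:Main} in general. Nor do they have deterministic models. For orthonormal $f,h$, the norm of $\mathrm{Tr}[X(f)]\,X(h)$ converges in law to twice the absolute value of a standard Gaussian variable.
\end{Remark}

\end{document}
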